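\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\bd{{\partial}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\R{\mathcal{R}}
\def\S{\mathcal{S}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Vertical and Non-Vertical Decomposition in Any Dimension\\
with Applications to Envelopes and Nearest-Neighbor Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agarwal, Ezra, and Sharir proved nearly tight bounds for the vertical decomposition of the complement of a union in $\reals^3$, and of the region below a lower envelope in $\reals^4$. They asked what happens in higher dimensions. We prove the following results.
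(i) For every $d\ge4$, the vertical decomposition of the complement of the union of $n$ simplices in $\reals^d$ can have $\Omega(n^{2d-4})$ prisms. This matches Koltun's upper bound up to subpolynomial factors, and disproves the conjectured bound of about $n^d$ for every $d\ge5$. For the region below a lower envelope the correct exponent is $2d-5$.
(ii) A different decomposition does much better. For every $d$ and $\eps>0$, the region below a lower envelope, or between two envelopes, of $n$ semi-algebraic functions in $\reals^d$ can be partitioned into $O(n^{d-1+\eps})$ prisms of constant complexity. The same proof shows that the overlay of any constant number of minimization diagrams in $\reals^k$ has complexity $O(n^{k+\eps})$, as had been conjectured; this was known for $k\le3$.
(iii) In $\reals^3$ we remove the subpolynomial factor from the output-sensitive terms of the bounds of Agarwal, Ezra, and Sharir, again with a different decomposition. In particular, $O(n^3)$ prisms suffice for any arrangement.

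As applications, we obtain small cuttings in all dimensions, and a data structure of size $O(n^{k+\eps})$ that evaluates the lower envelope of $n$ $k$-variate functions in $O(\log n)$ time.
\end{abstract}

\section{Introduction}

Consider a family $\S$ of $n$ semi-algebraic sets of constant complexity in $\reals^d$. Their boundaries cut space into connected cells, which form the \emph{arrangement} $\A(\S)$. A single cell may involve all $n$ sets. Random sampling and divide-and-conquer, however, need cells that can be described by a constant number of polynomials of constant degree. One therefore subdivides the cells of $\A(\S)$, or those of a substructure such as the complement $\C(\S)$ of the union, into \emph{prisms} of constant complexity. Prisms are defined by induction on the dimension. The space $\reals^0$ is a prism, and a prism in $\reals^d$ is either the graph of a continuous semi-algebraic function over a prism in $\reals^{d-1}$, or the open band between two such graphs, one above the other and possibly at infinity. The aim is to use not many more prisms than the structure has faces in the worst case.

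The standard method is \emph{vertical decomposition}. It groups the points of a cell according to the faces that they see directly below and above them, projects each group to $\reals^{d-1}$, and recurses. In this paper we determine the worst-case size of this decomposition, up to subpolynomial factors, in every dimension $d\ge5$. It is much larger than expected. We then show that, for envelopes, another method attains the expected size.

Throughout, dimensions and the complexity of the input objects are fixed. We write $O^*(f(n))$ for a bound that is $O(f(n)n^\eps)$ for every $\eps>0$.

\paragraph{Related work.}
The cylindrical algebraic decomposition of Collins~\cite{Col} has $n^{2^{O(d)}}$ prisms. Chazelle et al.~\cite{CEGS} bounded the size of the vertical decomposition by $O^*(n^{2d-3})$ for $d\ge3$, and Koltun~\cite{Kol} improved this to $O^*(n^{2d-4})$ for $d\ge4$. The truth has long been conjectured to be close to $n^d$; see~\cite{SA}.

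Agarwal, Ezra, and Sharir~\cite{AES24,AES26} treated substructures. (The later paper repairs a gap in the earlier proof.) Let $U(m)$ bound the complexity of the union of any $m$ or fewer sets of $\S$. In $\reals^3$ they proved that the vertical decomposition of $\C(\S)$ has size $O^*(n^2+U(n))$, and that of $\A(\S)$ has size $O^*(n^2+X)$, where $X$ is the number of vertices. In $\reals^4$ they proved the bound $O^*(n^3)$ for the region below the lower envelope of $n$ trivariate functions. The paper~\cite{AES24} ends by asking whether Koltun's bound can be improved for $d\ge5$, and whether other substructures in $\reals^4$ have small vertical decompositions. The case of a \emph{sandwich region}, lying above one envelope and below another, goes back to Koltun and Sharir~\cite{KS}.

The lower envelope of $n$ $k$-variate functions has complexity $O^*(n^k)$~\cite{Sh}, and so does its projection to $\reals^k$, the \emph{minimization diagram}. The same bound for the overlay of two diagrams was proved for $k=2$ by Agarwal, Schwarzkopf, and Sharir~\cite{ASS}, and for $k=3$ by Koltun and Sharir~\cite{KS}. To our knowledge it has remained a conjecture for $k\ge4$.

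Polynomial partitioning~\cite{GK,Guth} is another way to divide space. Agarwal et al.~\cite{AAEZ} apply it recursively to get point location in $\A(\S)$ with $O^*(n^d)$ storage. It is remarked in~\cite{AES26} that the technique yields $O^*(n^d)$ cells for a full arrangement, but gives no better bounds for substructures. We show that it does give better bounds for envelopes.

\paragraph{Our contributions.}
There are three groups of combinatorial results, followed by applications.

\smallskip
\noindent\textbf{\textit{Vertical decomposition}} (Section~\ref{sec:lower}).
For $d\ge4$ we construct $n$ simplices in general position such that a single cell of the complement of their union has a vertical decomposition of size $\Omega(n^{2d-4})$. The same bound holds for a sandwich region. Thus both questions of~\cite{AES24} have negative answers. For the region below a lower envelope we obtain $\Omega(n^{2d-5})$, which is also tight up to subpolynomial factors. So the envelope theorem of~\cite{AES24,AES26} does not extend to vertical decompositions in $\reals^5$, where the exponent is $5$ rather than $4$.

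\smallskip
\noindent\textbf{\textit{Envelopes in any dimension}} (Section~\ref{sec:env}).
That theorem does extend if the decomposition may be chosen differently. We partition any sandwich region in $\reals^d$ into $O(n^{d-1+\eps})$ prisms of constant complexity, and prove the overlay conjecture in all dimensions. The main new step is a short pigeonhole argument (Lemma~\ref{lem:pigeon}). It shows that almost every function attains the envelope in as few cells of a polynomial partition as if it did so only along a hypersurface. The complexity of our prisms is independent of $n$, but it depends on $\eps$.

\smallskip
\noindent\textbf{\textit{Optimal bounds in $\reals^3$}} (Section~\ref{sec:three}).
Combining~\cite{AES26} with Chazelle's hierarchical cuttings~\cite{Ch}, we decompose $\C(\S)$ into $O(U(n))$ prisms whenever $U(m)/m^\gamma$ is nondecreasing for some $\gamma>2$. We also decompose $\A(\S)$ into $O(n^{2+\eps}+X)$ prisms. We do not obtain a bound in terms of $U$ for arbitrary unions in dimension $d\ge4$.

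\smallskip
\noindent\textbf{\textit{Cuttings and searching}} (Section~\ref{sec:app}).
We derive $(1/r)$-cuttings of size $O(r^{d-1+\eps})$ for sandwich regions, and logarithmic-time point location in minimization diagrams of any dimension.

\section{Vertical Decomposition of the Complement of the Union in $\reals^d$}
\label{sec:lower}

Our examples are polyhedral, so we spell out the definition for an open polyhedral set $\Pi\subseteq\reals^d$. Call the first coordinate vertical. Each point of $\Pi$ lies on a maximal open vertical segment in $\Pi$. Group together the points whose segments end in the relative interiors of the same two facets, the \emph{floor} and the \emph{ceiling}, either of which may be at infinity. The connected components of these groups are the \emph{stage-$1$ cells}. Each is projected along the first coordinate, the projection is decomposed recursively, and the pieces are lifted back. After $i$ rounds, a \emph{stage-$i$ cell} has the form
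\begin{equation}\label{eq:stage}
\{x \mid (x_{i+1},\ldots,x_d)\in\Pi_i,\ \ \varphi_l(x_{l+1},\ldots,x_d)<x_l<\psi_l(x_{l+1},\ldots,x_d)\ \text{ for } l\le i\}.
\end{equation}
Here the \emph{base} $\Pi_i$ is an open polyhedral set, and each $\varphi_l$, $\psi_l$ is affine or infinite. We regard $\Pi$ as the only stage-$0$ cell. Distinct stage-$i$ cells are disjoint, and each contains at least one prism of the final decomposition.

The idea is to let the successive ceilings read off the digits of one coordinate $u$, and the successive floors the digits of another coordinate $v$. Each round then multiplies the number of cells by about $n^2$. The digits come from iterating a zigzag map, in the spirit of the Klee--Minty cube~\cite{KM}.

\paragraph{The construction.}
Put $j=d-2$ and name the coordinates $z_1,\ldots,z_j,u,v$, in the order of their elimination. Fix an integer $q\ge1$, put $L=2q+1$, and let
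\[
T(w)=\min_{0\le k\le q}|2qw-2k| \qquad (w\in\reals).
\]
The function $T$ is $2q$-Lipschitz and maps $[0,1]$ to itself. It maps each of the $2q$ \emph{pieces} $\bigl(\frac{l}{2q},\frac{l+1}{2q}\bigr)$, $0\le l<2q$, affinely onto $(0,1)$, by a different formula on each piece. Define affine functions on $\reals^d$ by $a_0=u$, $b_0=v$, and
\[
a_i=z_i+La_{i-1}-(L+1),\qquad b_i=-z_i+Lb_{i-1}-(L+1)\qquad(1\le i\le j).
\]
The input consists of the $n=2j(q+1)$ \emph{wedges}
\[
A_{i,k}=\{a_i\ge|2qa_{i-1}-2k|\},\qquad B_{i,k}=\{b_i\ge|2qb_{i-1}-2k|\}\qquad(1\le i\le j,\ 0\le k\le q),
\]
each the intersection of two halfspaces. The complement of their union is
\[
\Pi=\{F_i<0 \text{ and } G_i<0 \text{ for all } i\},\qquad\text{where } F_i=a_i-T(a_{i-1}),\quad G_i=b_i-T(b_{i-1}).
\]
Since $L>2q$, the function $Lw-T(w)$ is strictly increasing. Hence $F_i$ is strictly increasing in each of $z_1,\ldots,z_i$, and it does not depend on $z_{i+1},\ldots,z_j$. Likewise $G_i$ is strictly decreasing in $z_1,\ldots,z_i$. For the same reason, each $A_{i,k}$ is the region above, and each $B_{i,k}$ the region below, the graph of a piecewise linear function with two pieces, in the $z_1$-direction. Thus $\Pi$ is a sandwich region.

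For $u,v\in(0,1)$, put $\alpha_0=u$, $\beta_0=v$, $\alpha_i=T(\alpha_{i-1})$, $\beta_i=T(\beta_{i-1})$, and
\[
h_i=\alpha_i-L\alpha_{i-1}+L+1,\qquad g_i=\beta_i-L\beta_{i-1}+L+1 .
\]
Note that $h_i,g_i\ge1$. By induction, $a_i=\alpha_i$ when $z_l=h_l$ for all $l\le i$, and $b_i=\beta_i$ when $z_l=-g_l$ for all $l\le i$. Consequently,
\begin{equation}\label{eq:corner}
F_i=z_i-h_i\ \text{ if } z_l=h_l \text{ for all } l<i,\qquad
G_i=-z_i-g_i\ \text{ if } z_l=-g_l \text{ for all } l<i.
\end{equation}

Prescribing the pieces that contain $\alpha_0,\ldots,\alpha_{j-1}$ confines $u$ to a nonempty open interval $I$. There are $(2q)^j$ such intervals. On each of them $h_1,\ldots,h_j$ are affine functions of $u$. Different intervals give different sequences of affine functions. Indeed, if the prescriptions first differ at $\alpha_{i-1}$, then $\alpha_{i-1}$ is the same nonconstant affine function in both cases, and $T$ is applied to it by different formulas. In the same way we get $(2q)^j$ intervals $J$ for $v$. Set
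\[
\tau_{I,J}=\{(z,u,v)\mid u\in I,\ v\in J,\ -g_i(v)<z_i<h_i(u)\ \text{ for } 1\le i\le j\}.
\]

\begin{lemma}\label{lem:box}
For $0\le i\le j$, the set $\tau=\tau_{I,J}$ lies in a single stage-$i$ cell of $\Pi$. In the description~\eqref{eq:stage} of this cell, $\varphi_l=-g_l$ and $\psi_l=h_l$ for all $l\le i$.
\end{lemma}

\begin{proof}
By~\eqref{eq:corner} and monotonicity, all the $F_i$ and $G_i$ are negative on $\tau$. So $\tau\subseteq\Pi$, which is the case $i=0$.

Assume the claim for $i-1$. The base $\Pi_{i-1}$ of the corresponding cell contains the projection $\tau'$ of $\tau$ along $z_1,\ldots,z_{i-1}$. Let $y$ be a point slightly above the relative interior of the facet $z_i=h_i$ of $\tau'$. We claim that $y\notin\Pi_{i-1}$. Otherwise, by~\eqref{eq:stage}, $\Pi$ would contain the points over $y$ whose coordinates $z_1,\ldots,z_{i-1}$ are just below $h_1,\ldots,h_{i-1}$. But $F_i>0$ at these points, by~\eqref{eq:corner} and continuity. Symmetrically, the points slightly below the facet $z_i=-g_i$ are not in $\Pi_{i-1}$.

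Thus, near the relative interior of each of these two facets, the open set $\Pi_{i-1}$ coincides with a halfspace. All points of the connected set $\tau'$ therefore have the same floor and ceiling in $\Pi_{i-1}$, lying on the hyperplanes $z_i=-g_i$ and $z_i=h_i$. This is the claim for $i$.
\end{proof}

It follows that the $(2q)^{2j}=\Omega(n^{2d-4})$ sets $\tau_{I,J}$ lie in distinct stage-$j$ cells. They all meet the square $\{z=0,\ 0<u,v<1\}$, which is contained in $\Pi$, so they lie in one connected component of $\Pi$.

\paragraph{General position.}
The bound does not come from degeneracy. Shrink $I$ and $J$ to their middle thirds. The closure of $\tau_{I,J}$ is then a polytope, combinatorially a cube. For each $i$ it meets exactly one wedge $A_{i,k}$, and does so in the relative interior of one facet. The hyperplane $H_i$ of that facet contains the vertices of the cube with $z_1=h_1,\ldots,z_i=h_i$, and has all the other vertices strictly on the side away from the wedge. The same holds for the wedges $B_{i,k}$.

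Now perturb all bounding hyperplanes slightly. Redefine $z_i=h_i$ to be the equation of the projection of $H_1\cap\cdots\cap H_i$ along $z_1,\ldots,z_{i-1}$, and redefine $g_i$ likewise. The new cube is close to the old one. Each $H_i$ contains the same vertices as before, and by continuity the other vertices remain strictly on the same side. The wedges that missed the closed cube still miss it. So the open cube lies in $\Pi$, and passing slightly beyond $z_i=h_i$ still moves the corner $z_1=h_1,\ldots,z_{i-1}=h_{i-1}$ into $A_{i,k}$; similarly for the floors. The proof of Lemma~\ref{lem:box} uses nothing else, and distinct sequences of affine functions remain distinct. Finally, all the cubes lie in a fixed ball, and within this ball each wedge coincides with a suitable large simplex.

\paragraph{Lower envelopes.}
Omit the wedges $B_{1,k}$ and redefine $b_1=v+a_1$, keeping the recursion for $b_2,\ldots,b_j$. Every remaining wedge is now the region above a graph in the $z_1$-direction, so $\Pi$ is the region below a lower envelope. Put $\beta_1=v+T(u)$ and $g_1=\infty$, and define $\beta_i$ and $g_i$ as before for $i\ge2$. For $i\ge2$ the function $G_i$ is increasing in $z_1$ and decreasing in $z_2,\ldots,z_i$. It equals $-z_i-g_i$ when $z_1=h_1$ and $z_l=-g_l$ for $1<l<i$.

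Prescribing the pieces of $\beta_1,\ldots,\beta_{j-1}$ confines $\beta_1$ to one of $(2q)^{j-1}$ intervals $J$. Replace $I\times J$ by the parallelogram $\{u\in I,\ \beta_1\in J\}$, on which all the finite $g_i$ and $h_i$ are affine. The proof of Lemma~\ref{lem:box} applies, using the corner just described for the floors. It gives $(2q)^{2j-1}=\Omega(n^{2d-5})$ distinct stage-$j$ cells. We have thus shown:

\begin{theorem}\label{thm:lower}
Let $d\ge4$ be fixed.

\noindent(a) There are $n$ simplices in general position in $\reals^d$ for which the vertical decomposition of a single cell of the complement of the union has $\Omega(n^{2d-4})$ prisms. The same bound holds for a sandwich region defined by $n$ piecewise linear functions with two pieces each.

\noindent(b) There are $n$ such functions of $d-1$ variables for which the vertical decomposition of the region below the lower envelope has $\Omega(n^{2d-5})$ prisms.
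\end{theorem}

Both exponents are best possible. For (a) this is Koltun's theorem~\cite{Kol}. For (b) and $d=4$ it is the envelope theorem of~\cite{AES26}. For (b) and $d\ge5$, the set where a given function attains the envelope is a union of cells in an arrangement of $O(n)$ surfaces in $\reals^{d-1}$. Koltun's theorem then gives $n\cdot O^*(n^{2d-6})$ prisms in total.

For $d=4$, every subfamily of the perturbed wedges defines a sandwich region, so $U(m)=O^*(m^3)$ by~\cite{KS}. Hence vertical decompositions in $\reals^4$ obey no bound of the form $O^*(n^3+U(n))$.

\section{Decomposition of Envelopes and Arrangements in Any Dimension}
\label{sec:env}

We work in $\reals^k$ and treat sets and functions together. Fix constants $b,t,\kappa$. An \emph{instance} consists of a family $\S$ of semi-algebraic sets and $t$ ordered families $\F_1,\ldots,\F_t$ of partially defined semi-algebraic functions. All these \emph{objects} have complexity at most $b$, and $n$ is their total number. A function has value $+\infty$ outside its domain. Among the functions of $\F_l$ that attain a finite minimum of $\F_l$ at $x$, let $\Lambda_l(x)$ consist of the first $\kappa$, or of all of them if there are fewer. We say that these functions are \emph{selected} at $x$. A set is \emph{homogeneous} if every $\Lambda_l$ is constant on it and every member of $\S$ either contains it or is disjoint from it. We assume neither continuity nor general position.

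\begin{theorem}\label{thm:main}
For every $\eps>0$ and every instance with $n$ objects, $\reals^k$ can be partitioned into $O(n^{k+\eps})$ homogeneous prisms of constant complexity. The constants depend only on $k,b,t,\kappa$, and $\eps$.
\end{theorem}

We use three known facts. Write $Z(p)$ for the zero set of a polynomial $p$.

\begin{description}
\item[(F1)] \cite{Col,BPR} Given $N$ semi-algebraic sets of complexity at most $b$ in $\reals^k$, there is a partition of $\reals^k$ into $O(N^{c(k)})$ prisms such that each set is a union of prisms. The complexity of each prism is bounded in terms of $b$ and $k$ alone. This is the cylindrical algebraic decomposition.
\item[(F2)] \cite{BB,ST} If $p\ne0$ has degree at most $D$, then $\reals^k\setminus Z(p)$ has $O(D^k)$ connected components. A semi-algebraic set of constant complexity and of dimension less than $k$ meets $O(D^{k-1})$ of them.
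\item[(F3)] \cite[Section 1]{Guth} Let $X_s=\prod_{i=1}^s\mathbb S^{2^{i-1}}$ be a product of spheres. For each nonzero $v\in\{0,1\}^s$, let $f_v:X_s\to\reals$ be a continuous function that is multiplied by $(-1)^{v_i}$ when the $i$th factor is negated. Then the $f_v$ have a common zero.
\end{description}

The \emph{trace} of a set $S\in\S$ is its boundary $\bd S$. The \emph{trace} of a function is the set of points where it is selected. The latter may be full-dimensional and of complexity growing with $n$. Nevertheless, on average it obeys the bound in (F2).

\begin{lemma}\label{lem:pigeon}
Let $p\neq0$ have degree at most $D$. The number of pairs consisting of an object and a component of $\reals^k\setminus Z(p)$ that meets its trace is at most $cD^{k-1}n+c_D$. Here $c$ depends only on $k,b,\kappa$, and $c_D$ is independent of $n$ and $p$.
\end{lemma}

\begin{proof}
The sets of $\S$ are handled by (F2). For two functions $f,g$ of the same family, let $\Gamma_{fg}$ be the union of the boundaries of $\{f<g\}$ and $\{f>g\}$. It has constant complexity and dimension less than $k$, so it meets at most $c_0D^{k-1}$ components, where $c_0=c_0(k,b)$. The \emph{pattern} of a function is the set of components that its trace meets. Call a pattern \emph{heavy} if it has more than $\binom{\kappa+1}{2}c_0D^{k-1}$ members.

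Suppose that $\kappa+1$ functions of one family have the same heavy pattern. Then some component $\tau$ in this pattern avoids $\Gamma_{fg}$ for every pair $f,g$ among them. As $\tau$ is connected, one of the relations $f<g$, $f=g$, $f>g$ holds throughout $\tau$. Each of $f,g$ attains the minimum somewhere in $\tau$, so the relation is $f=g$. The $\kappa+1$ functions thus coincide on $\tau$, and the last of them is selected nowhere in $\tau$. This is a contradiction.

There are $2^{O(D^k)}$ patterns, so at most $t\kappa2^{O(D^k)}$ functions have a heavy pattern. Their contribution is absorbed in $c_D$. Every other function contributes $O(D^{k-1})$.
\end{proof}

Next we spread these incidences evenly. The argument is Guth's~\cite{Guth}. He states it for varieties, and we repeat it because our traces are more general. For a tuple $p=(p_1,\ldots,p_s)$ of polynomials and $w\in\{0,1\}^s$, let
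\[
O_w(p)=\{x\mid(-1)^{w_i}p_i(x)>0 \text{ for all } i\}.
\]

\begin{lemma}\label{lem:part}
There is a constant $c_1=c_1(k,b,\kappa)$ with the following property. For every $s$ there is an $n_0$ such that every instance with $n\ge n_0$ objects admits nonzero polynomials $p_1,\ldots,p_s$, of degree $O(2^{s/k})$, for which each $O_w(p)$ meets the traces of at most $c_12^{-s/k}n$ objects.
\end{lemma}

\begin{proof}
Identify the $i$th factor of $X_s$ with the unit sphere in a $(2^{i-1}+1)$-dimensional space of polynomials of degree $O(2^{i/k})$. For $p\in X_s$, the product $p_1\cdots p_s$ has degree at most $D=O(2^{s/k})$. Each component of the complement of its zero set lies in one $O_w(p)$. By Lemma~\ref{lem:pigeon}, the number of pairs of an object and an index $w$ such that $O_w(p)$ meets the trace is at most $M=cD^{k-1}n+c_D$, for every $p\in X_s$.

For a trace $A$ and $\delta>0$, define
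\[
I_\delta(A,p,w)=\min\Bigl\{1,\ \frac1\delta\sup_{x\in A,\ |x|\le1/\delta}\max\bigl\{0,\ \min_i(-1)^{w_i}p_i(x)\bigr\}\Bigr\},
\]
where the supremum of the empty set is $0$. This is continuous in $p$, and it vanishes if $A$ misses $O_w(p)$. Let $W_\delta(p,w)$ be its sum over the traces of all objects. Then $\sum_wW_\delta(p,w)\le M$.

The functions $f_v(p)=\sum_w(-1)^{v\cdot w}W_\delta(p,w)$ satisfy the hypothesis of (F3), so they have a common zero $p^\delta$. All nontrivial Fourier coefficients of $W_\delta(p^\delta,\cdot)$ vanish. This function is therefore constant, with value at most $M/2^s$.

Choose a sequence $\delta\to0$ along which $p^\delta$ converges to some $p\in X_s$. If $A$ meets $O_w(p)$, then $I_\delta(A,p^\delta,w)=1$ for all sufficiently small $\delta$ in the sequence. So $O_w(p)$ meets the traces of at most $M/2^s$ objects. For $n\ge c_D$ this is $O(2^{-s/k}n)$.
\end{proof}

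\noindent{\bf Proof of Theorem~\ref{thm:main}.}
We use induction on $k$, for all $b$ and $\eps$ at once. The case $k=0$ is trivial. Choose $s$ so large that $\rho=2^{s/k}/c_1$ satisfies $\rho\ge2$ and $2^s\le\rho^{k+\eps/2}$.

We build a tree, much as in~\cite{AAEZ}. Each node has a region $Y$ and a subinstance, whose objects we call \emph{active}. We maintain two properties:
\begin{itemize}
\item[(i)] the boundary of every inactive set misses $Y$;
\item[(ii)] at every point of $Y$, the subinstance selects the same functions as the full instance.
\end{itemize}
At the root, $Y=\reals^k$ and all objects are active. A node with fewer than $n_0$ active objects is a leaf. At any other node we apply Lemma~\ref{lem:part} to the subinstance, and create a child with region $Y\cap O_w(p)$ for each $w$. The active objects of the child are those whose traces, in the parent's subinstance, meet $O_w(p)$. Property (i) is preserved. So is (ii), because deleting functions that are not selected at a point does not change the selection there.

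At depth $i$ there are at most $\rho^{(k+\eps/2)i}$ nodes, each with at most $n/\rho^i$ active objects. So the depth is $O(\log n)$, there are $O(n^{k+\eps/2})$ nodes, and every region is defined by $O(\log n)$ polynomials of constant degree. The space is the disjoint union of the leaf regions and of the sets $Y\cap Z$ at the inner nodes, where $Z=Z(p_1\cdots p_s)$.

Consider an inner node with $m$ active objects. By (F1), $Z$ is a disjoint union of $O(1)$ prisms of constant complexity. A coordinate projection maps each of them bijectively onto an open prism in some $\reals^{k'}$ with $k'<k$. Transfer the active objects to that open prism, making them empty or undefined outside it. Their complexity grows, but remains bounded. Apply the induction hypothesis in $\reals^{k'}$, clip the resulting prisms to the open prism, and map them back. This partitions $Z$ into $O(m^{k-1+\eps/2})$ sets $V$ of constant complexity, each homogeneous for the subinstance. The number of these sets over all inner nodes at depth $i$ is
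\[
O\bigl(\rho^{(k+\eps/2)i}(n/\rho^i)^{k-1+\eps/2}\bigr)=O(\rho^in^{k-1+\eps/2})=O(n^{k+\eps/2}).
\]
At a leaf, apply (F1) to the active sets, the domains of the active functions, and the sets $\{f<g\}$ for active $f,g$. This partitions $\reals^k$ into $O(1)$ sets $V$ of constant complexity that are homogeneous for the subinstance.

We have now partitioned $\reals^k$ into $O(n^{k+\eps/2}\log n)$ sets of the form $Y\cap V$. Each is defined by $O(\log n)$ sets of constant complexity, so (F1) splits it into $(\log n)^{O(1)}$ prisms of constant complexity. Such a prism is connected, lies in $Y$, and is homogeneous for the subinstance. By (i) and (ii), it is homogeneous for the full instance. The total number of prisms is $O(n^{k+\eps})$.
\hfill$\Box$\medskip

\begin{corollary}\label{cor:main}
Let $\eps>0$, and let all the objects below be semi-algebraic of constant complexity.

\noindent(a) Let $\F$ and $\G$ be families of $(d-1)$-variate functions, $n$ in total. The sandwich region
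\[
\bigl\{(x,y)\in\reals^d\mid \max_{f\in\F}f(x)<y<\min_{g\in\G}g(x)\bigr\},
\]
where the extrema range over the functions defined at $x$, can be partitioned into $O(n^{d-1+\eps})$ prisms of constant complexity. Taking $\F=\emptyset$ gives the region below a lower envelope.

\noindent(b) The overlay of the minimization diagrams of a constant number of families of $k$-variate functions in general position, $n$ in total, has $O(n^{k+\eps})$ faces.

\noindent(c) The arrangement of $n$ sets in $\reals^d$, and hence the complement of their union, can be partitioned into $O(n^{d+\eps})$ prisms of constant complexity.
\end{corollary}

\begin{proof}
For (a), apply Theorem~\ref{thm:main} with $k=d-1$ and $\kappa=1$ to $\{-f\mid f\in\F\}$ and $\G$. Over each prism the sandwich region is determined by at most two functions, and (F1) splits this part of it into $O(1)$ prisms.

For (b), a face is a maximal connected set on which the set of functions attaining each envelope is constant. In general position only boundedly many functions attain an envelope at any point. Take $\kappa$ to be this bound. Then $\Lambda_l(x)$ consists of all the minimizers, so every prism lies in a single face.

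For (c), apply the theorem with $t=0$ to the sets and their boundaries.
\end{proof}

The exponents cannot be lowered in general, since a minimization diagram and an arrangement in $\reals^k$ can both have $\Omega(n^k)$ faces~\cite{SA}. Part (c) is essentially the remark from~\cite{AES26} mentioned in the introduction, with the cells turned into prisms.

\section{Optimal Decompositions in $\reals^3$}
\label{sec:three}

In this section, as in~\cite{AES24,AES26}, a decomposition is a family of disjoint open prisms whose closures cover the structure in question. We use the following result of~\cite{AES26}, which is stated there to hold without general position: the vertical decomposition of an arrangement of $s$ constant-complexity semi-algebraic sets in $\reals^3$ with $\chi$ vertices has $O^*(s^2+\chi)$ prisms. We sharpen the output-sensitive term by Chazelle's method of rich and poor cells~\cite{Ch}.

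\begin{theorem}\label{thm:three}
Let $\S$ be a family of $n$ semi-algebraic sets of constant complexity in general position in $\reals^3$.

\noindent(a) Suppose that $U(m)\ge1$ bounds the complexity of the union of any $m$ or fewer sets of $\S$, and that $U(m)/m^\gamma$ is nondecreasing for some constant $\gamma>2$. Then $\C(\S)$ can be decomposed into $O(U(n))$ prisms of constant complexity.

\noindent(b) If $\A(\S)$ has $X$ vertices, then it can be decomposed into $O(n^{2+\eps}+X)$ prisms of constant complexity, for any $\eps>0$. In particular, $O(n^3)$ prisms always suffice.
\end{theorem}

\begin{proof}
Use coordinates $x,y,z$, with $z$ vertical. Call an open prism \emph{admissible} if it has the following form, where any of its sides may be absent. Its floor and ceiling lie on boundaries of input sets. Its $xy$-projection is bounded by two $y$-parallel segments and two arcs. Each arc lies on the projection of an intersection curve of two input boundaries, or of a silhouette or singular curve of one. Admissible prisms have uniformly bounded complexity.

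Let $\Delta$ be admissible and let $\R\subseteq\S$. Form the arrangement of the facets of $\Delta$ and the patches $\bd S\cap\Delta$, for $S\in\R$, and take its vertical decomposition inside $\Delta$. The resulting prisms are admissible, since any new edge on a vertical wall of $\Delta$ projects into the boundary of the projection of $\Delta$. Call a point on three input boundaries a \emph{triple point}. If $\R$ has no triple point in $\Delta$, then this arrangement has $O(|\R|^2)$ vertices, and the decomposition has $O^*(|\R|^2)$ prisms.

Fix a small $\eta>0$ and a large integer $K$. Put $s=cK\log K$ for a large constant $c$, and $m_i=n/K^i$. We construct families $\Xi_i$ of disjoint admissible prisms, each meeting at most $m_i$ input boundaries, starting from $\Xi_0=\{\reals^3\}$. In case (a) we discard every prism that is contained in an input set.

Suppose that $m_i\ge s$. Call $\Delta\in\Xi_i$ \emph{rich} if it contains more than $\frac12(m_i/s)^3$ triple points, and \emph{poor} otherwise. Sample each set whose boundary meets $\Delta$ independently with probability $s/m_i$. By the $\eps$-net theorem~\cite{HW}, with probability greater than $1/2$ the sample has at most $2s$ members, and every admissible prism in $\Delta$ that avoids the sampled boundaries meets at most $m_i/K$ input boundaries. If $\Delta$ is poor, then with probability at least $1/2$ the sample has no triple point in $\Delta$. Fix a sample with all the applicable properties, decompose $\Delta$ as above, and put the pieces in $\Xi_{i+1}$. A poor prism yields $O(s^{2+\eta})\le K^{2+2\eta}$ pieces, if $K$ is large enough. A rich prism yields $O(1)$ pieces, with a constant depending on $K$.

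We stop at the first $h$ with $m_h<s$. Each prism of $\Xi_h$ is then split into $O(1)$ pieces using all the boundaries that meet it, and in case (a) we keep the pieces outside the union. Let $r_i$ be the number of rich prisms in $\Xi_i$. We have $|\Xi_{i+1}|\le K^{2+2\eta}|\Xi_i|+O(r_i)$ and $K^{h-i}\le m_i$, so
\[
|\Xi_h|=O\Bigl(n^{2+2\eta}+\sum_{i<h}r_i\,m_i^{2+2\eta}\Bigr).
\]
In case (b), $r_i=O(X/m_i^3)$. For $2\eta\le\min\{\eps,1/2\}$ the sum is geometric, and the bound is $O(n^{2+\eps}+X)$.

In case (a), any set containing a point of $\Delta\in\Xi_i$ has a boundary that meets $\Delta$. So a triple point in $\Delta$ lies in at most $m_i$ sets. By the Clarkson--Shor bound~\cite{CS}, there are $O(m_i^3U(n/m_i))$ such triple points altogether. Hence $r_i=O(U(n/m_i))=O(U(n)m_i^{-\gamma})$. For $2+2\eta<\gamma$ the sum is $O(U(n))$, and $n^{2+2\eta}\le n^\gamma\le U(n)$.
\end{proof}

\section{Cuttings and Nearest-Neighbor Searching}
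\label{sec:app}

A \emph{$(1/r)$-cutting} of a structure defined by $n$ sets or function graphs is a family of disjoint prisms of constant complexity that covers the structure, such that each prism is crossed (met but not contained) by at most $n/r$ of the objects.

\begin{theorem}
For every $\eps>0$, a sandwich region in $\reals^d$ has a $(1/r)$-cutting of size $O(r^{d-1+\eps})$, and an arrangement in $\reals^d$ has one of size $O(r^{d+\eps})$.
\end{theorem}

\begin{proof}
Apply Corollary~\ref{cor:main}, with $\eps/2$, to a random sample of $O(r\log r)$ objects. The sandwich region of the sample contains that of the whole input. The prisms have complexity independent of $r$, and no sampled object crosses them. By the $\eps$-net theorem~\cite{HW}, with positive probability each is crossed by at most $n/r$ objects.
\end{proof}

For the next result we use the real RAM in which semi-algebraic problems of constant size are solved in constant time. The data structure follows Clarkson's scheme~\cite{Cl}.

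\begin{theorem}\label{thm:ds}
Let $\eps>0$. A family $\F$ of $n$ $k$-variate semi-algebraic functions of constant complexity can be preprocessed, in $O(n^{k+\eps})$ expected time and storage, so that a function attaining the lower envelope at a query point can be found in $O(\log n)$ time.
\end{theorem}

\begin{proof}
Fix a large constant $r$, and store families of constant size explicitly. Otherwise draw a sample $\R$ of $O(r\log r)$ functions, with lower envelope $E_\R$. Partition $\reals^k$ for $\R$ by Theorem~\ref{thm:main}, using $t=\kappa=1$ and $\eps/2$. The existence of such a partition, with given bounds on its size and complexity, is a first-order statement of constant size. So one can be found in constant time.

For each prism $\sigma$, let $\F_\sigma$ consist of the functions that are smaller than $E_\R$ somewhere on $\sigma$. On $\sigma$, the envelope $E_\R$ is a single function or $+\infty$, and $\F_\sigma\cap\R=\emptyset$. By the $\eps$-net theorem, with probability at least $1/2$ all the $\F_\sigma$ have size at most $n/r$. We resample until this holds, and recurse on each $\F_\sigma$.

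A query finds its prism $\sigma$ by brute force. It returns the smaller of the function attaining $E_\R$ on $\sigma$ and the recursive answer from $\F_\sigma$. This takes $O(\log n)$ time. Storage and expected preprocessing obey $S(n)\le O((r\log r)^{k+\eps/2})S(n/r)+O(n)$, which gives $S(n)=O(n^{k+\eps})$ for large $r$.
\end{proof}

Lines in $\reals^3$ have four parameters, and the squared distance from a line to a fixed object of constant complexity is a semi-algebraic function of them. Theorem~\ref{thm:ds} therefore finds the nearest neighbor of a query line, among $n$ points, lines, or any other such objects, in $O(\log n)$ time with $O(n^{4+\eps})$ storage. For points and lines, the query time proved in~\cite[Section 8]{AES24} with this storage is $O^*(1)$.

\section{Conclusion}

We showed that Koltun's bound for vertical decomposition is essentially tight in every dimension $d\ge4$, and found the tight exponent for lower envelopes. A decomposition based on polynomial partitioning avoids these lower bounds, and is nearly optimal for envelopes, sandwich regions, and overlays in all dimensions. The following questions remain open.
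\begin{itemize}
\item For $d\ge4$, can the complement of an arbitrary union in $\reals^d$ be decomposed into $O^*(n^{d-1}+U(n))$ prisms of constant complexity? Theorem~\ref{thm:lower} rules out vertical decomposition, and Corollary~\ref{cor:main} gives this bound only for sandwich regions.
\item Can the complexity of the prisms in Theorem~\ref{thm:main} be made independent of $\eps$? Do $O(n^d)$ prisms suffice for arrangements when $d\ge4$, as they do for $d=3$?
\item Our lower bound uses nonconvex cells. How large can the vertical decomposition of an arrangement of hyperplanes be for $d\ge5$?
\end{itemize}

\end{document}
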